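\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lin}[1]{\langle #1\rangle}

\begin{document}
\title[Tight embeddings of projective spaces]
{Tight topological embeddings of projective spaces in maximal codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C42; Secondary: 52B70, 52A20, 57Q35}
\keywords{Tight embedding, real projective space, complex projective space,
Veronese embedding, Kuiper--Pohl theorem, convex cone}

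\begin{abstract}
Kuiper and Pohl proved that a tight topological embedding of $\R P^2$ spanning
$5$-space is either the Veronese surface or the $6$-vertex triangulation. We
solve the corresponding problem for real and complex projective spaces of all
dimensions, without any regularity assumption.

A tight topological embedding of $\R P^n$, $\C P^n$ or $\mathbb{H}P^n$ spans at
most as many dimensions as the Veronese embedding, namely $n(n+3)/2$, $n(n+2)$ or
$n(2n+3)$. For $\R P^n$ and $\C P^n$ with $n\geq 3$, the Veronese embedding is
the only one attaining this bound, up to projective transformations. In
particular, tightness in maximal codimension forces these manifolds to be
algebraic, and the polyhedral models of the projective planes have no analogues
in higher dimensions.
\end{abstract}
\maketitle

\section{Introduction}

An embedding of a closed manifold into euclidean space $\mathbb{E}^N$ is
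\emph{tight} if the homology of its intersection with any half-space injects
into the homology of the manifold. It is \emph{substantial} if its image lies in
no proper affine subspace. A basic problem of the theory is to find the largest
$N$ for which a given manifold has a tight substantial embedding, and to describe
the embeddings for which this maximum is attained. See \cite{BK,Ku,Kui2} for
surveys.

The classical examples are the projective spaces over $\D=\R,\C,\mathbb{H}$.
Put $m=\dim_\R\D$. The \emph{Veronese embedding} sends a one-dimensional
subspace of $\D^{n+1}$ to the orthogonal projection onto it. It is tight
\cite{Tai}, and it spans an affine space of dimension
\[ N_m(n)=n+m\,\frac{n(n+1)}{2}. \]
For smooth embeddings, the second fundamental form at a non-degenerate minimum of
a height function gives Kuiper's bound $N\le d(d+3)/2$ for $d$-manifolds, see
\cite{Kui1}. Little and Pohl \cite{LP} showed that, for $d\geq2$, equality
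characterises the real Veronese embedding. The smooth projective planes in
maximal codimension were determined by Kuiper \cite{Kui2} and by Niebergall and
Thorbergsson \cite{NT}.

Without smoothness the picture changes. Tight polyhedral surfaces can span
arbitrarily many dimensions \cite{Ba1}, and the $6$-vertex $\R P^2$ and the
$9$-vertex $\C P^2$ are tight polyhedra in the Veronese dimensions $5$ and $8$
\cite{Ba2,KB}. Kuiper and Pohl \cite{KP} proved that the Veronese surface and the
$6$-vertex polyhedron are the only tight substantial \emph{topological}
embeddings of $\R P^2$ into $\mathbb{E}^5$. For $n\geq3$ much less is known. The
first tight polyhedral $\R P^3$ was found only recently by K\"uhnel and Spreer
\cite{KS}, who ask about $\R P^4$ and $\C P^3$. To our knowledge, the maximal
codimension had not been determined for any $n\geq 3$.

\medskip

Our main results are the following.
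\begin{itemize}
\item Every tight substantial topological embedding $\D P^n\to\mathbb{E}^N$
satisfies $N\le N_m(n)$ (Theorem~\ref{thm:bound}).
\item If $\D=\R$ or $\C$, $n\geq 3$ and $N=N_m(n)$, then the image is
projectively equivalent to that of the Veronese embedding
(Theorem~\ref{thm:main}).
\end{itemize}
Consequently, a tight polyhedral $\R P^n$ or $\C P^n$ with $n\geq 3$ must span
strictly fewer dimensions than the smooth model (Corollary~\ref{cor:poly}). We do
not decide whether such polyhedra exist in smaller codimension.

\medskip

In Section~\ref{sec:cones} we pass from an embedding to the convex cone over it,
and attach a cohomological rank to each face. Section~\ref{sec:bound} proves the
bound. Here a tensor product of $n$ complexes of sheaves on the space of height
functions takes the place of the second fundamental form. In
Section~\ref{sec:faces} we show that, in the case of equality, the faces behave
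like those of a cone of positive semidefinite matrices.
Section~\ref{sec:rigid} classifies these cones. The argument includes the planes
and does not use \cite{KP} or \cite{LP}. Open problems are collected in
Section~\ref{sec:problems}.

The study of faces is Kuiper's method of top-sets \cite{Kui2}. The computation
with half-spaces in Section~\ref{sec:bound} is the one behind the Fourier--Sato
transform \cite[Section 3.7]{KaSch}. The constructions in
Section~\ref{sec:faces} are modelled on shorted operators \cite{AT} and on the
tangential projections in Zak's work on Severi and Scorza varieties \cite{Zak}.

\section{Tight cones and the rank of a face}
\label{sec:cones}

We use \v{C}ech cohomology, equivalently sheaf cohomology, with coefficients in a
field $\F$. For real projective spaces $\F=\mathbb{Z}_2$, otherwise $\F$ is
arbitrary. A compact set $X\subset\mathbb{E}^N$ is \emph{tight} if $H^*(X)$ maps
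onto the cohomology of the intersection of $X$ with every closed half-space. For
an embedded manifold this follows, by continuity of \v{C}ech cohomology, from
injectivity in singular homology for open half-spaces.

We identify $\mathbb{E}^N$ with $\{\mathbf{1}=1\}\subset E=\R^{N+1}$, where
$\mathbf 1$ is a linear functional, and assume that $X$ spans $E$. Put
\[ C=\R_{\geq0}\,X,\qquad K=\operatorname{conv}C,\qquad
X_f=X\cap\{f\le 0\}\quad (f\in E^*). \]

\begin{defi}[Tight cone]
Fix $m\geq1$. We call $K$, together with $C$, a \emph{tight cone of rank $r$} if
$X$ is tight and $H^*(X)=\F[u]/(u^r)$ with $\deg u=m$. In this case
$H^*(X_f)=\F[u]/(u^{\rho(f)})$ for an integer $0\le\rho(f)\le r$. The cone is
\emph{full} if $\rho(f)=r$ implies $f\le0$ on $K$. It is \emph{extremal} if it is
full and its dimension is
\[ h_r=r+m\,\frac{r(r-1)}{2}. \]
\end{defi}

\begin{exa}
\label{exa:manifold}
A tight substantial $\D P^n\subset\mathbb{E}^N$ gives a tight cone of rank $n+1$.
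It is full, because a proper compact subset of a closed connected manifold has no
top-dimensional cohomology. It is extremal precisely if $N=N_m(n)$. The Veronese
embedding gives the \emph{Hermitian cone} of positive semidefinite matrices, with
$C$ the matrices of rank at most one. The $6$-vertex $\R P^2$ and the $9$-vertex
$\C P^2$ give extremal cones that are simplicial.
\end{exa}

The least $s$ for which $u^s$ vanishes on a compact subset of $X$ is monotone in
the subset, and it is unchanged on small compact neighbourhoods. Hence $\rho$ is
upper semicontinuous.

\begin{lem}
\label{lem:topset}
Let $F\neq0$ be a face of a tight cone. Then $H^*(X)\to H^*(X\cap F)$ is onto,
and $F$, together with $C\cap F$, is a tight cone of some rank $\rk F$. There is
an $f\in E^*$ with $f<0$ on $F\setminus0$ and $\rho(f)=\rk F$.
\end{lem}

\begin{proof}
Suppose that $F=F'\cap\ker g$, where $F'$ is a face and $g\geq0$ on $F'$. Then
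$X_f\cap F$ is the decreasing intersection of the sets $X_{f+tg}\cap F'$ as
$t\to\infty$. Every face is reached from $K$ in finitely many such steps. So each
neighbourhood of $X_f\cap F$ contains a set $X_{f'}\supset X_f\cap F$. The
assertions follow from continuity. For strict negativity, subtract a small
multiple of $\mathbf 1$.
\end{proof}

\noindent
{\bf Notation for faces.}
We put $\rk 0=0$. The rank $\rk p$ of a point $p\in K$ is that of the smallest
face containing it. We write $\lin F$ for the linear span of $F$, $F^*$ for the
dual cone in $\lin F^*$, and $F\vee G$ for the \emph{join}, the smallest face
containing $F$ and $G$. The relation $p\le p'$ means $p'-p\in K$. Two faces
\emph{meet} if their intersection is non-zero, and are \emph{disjoint} otherwise.
A \emph{facet} is a face of codimension one. A \emph{ray} is a one-dimensional
face, and we use the same letter for a ray and a generator.

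We write $F\oplus G$ for a sum of cones with independent spans. Its faces are the
sums of a face of $F$ and a face of $G$. A non-simplicial $3$-dimensional cone is
not such a sum in a non-trivial way. So, as a face of $F\oplus G$, it lies in $F$
or in $G$.

\section{The maximal codimension}
\label{sec:bound}

\noindent
{\bf Sheaves on the space of height functions.}
We work in the derived category of sheaves of $\F$-vector spaces and use proper
base change and the K\"unneth formula \cite[Chapter II]{KaSch}. Graded vector
spaces are regarded as constant complexes.

Let $K$ be a tight cone of rank $r$ and let $F$ be a face of rank $s$. Unless we
say otherwise, $F=0$ and $s=0$. Let $B\subset E^*$ be a closed cone, not
necessarily convex, whose elements vanish on $F$. For $j\geq1$ put
\[ Y_j=\{(f,x_1,\ldots,x_j)\in B\times(X\setminus F)^j \mid f(x_i)\le0
\text{ for all } i\}. \]
Let $\A$ be the derived direct image with proper supports of the constant sheaf
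under $Y_1\to B$. Its stalk at $f$ is $H^*(X_f,X\cap F)$, with basis $u^a$,
$s\le a<\rho(f)$. For $s\le i\le r$ let $W_i\subset H_c^*(X\setminus F)$ be the
span of the $u^a$ with $s\le a<i$. Restriction from $B\times(X\setminus F)$ to
$Y_1$ gives morphisms $W_i\to\A$, which we complete to distinguished triangles
\[ W_i\longrightarrow\A\longrightarrow\A_i\longrightarrow W_i[1]. \]
We shall use four facts.

\begin{enumerate}
\item[(A1)] The stalk of $\A_i$ at $f$ is zero if $\rho(f)=i$. On the closed set
$Z=\{f\in B\mid\rho(f)=r\}$ the morphism $W_r\to\A$ is an isomorphism, so there
$\A_i$ is the constant complex $W_r/W_i$.
\item[(A2)] A product $\bigotimes_{i\in I}\A_i$ is an iterated extension of the
\emph{terms}
\[ \A^{\otimes|J|}\otimes\bigotimes_{i\in I\setminus J}W_i[1],\qquad J\subset I, \]
with the term $J=\emptyset$ as the last quotient.
\item[(A3)] We have $H_c^*(B;\A^{\otimes j})=H_c^*(Y_j)$. The fibre of $Y_j$ over
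$x\in(X\setminus F)^j$ is $B(x)=\{f\in B\mid f(x_i)\le 0\text{ for all }i\}$. If
all $H^*_c(B(x))$ vanish below a given degree, then so does $H^*_c(Y_j)$, by the
Leray spectral sequence.
\item[(A4)] A closed convex cone has $H_c^*=0$ unless it is a linear subspace. If
$B$ is a linear subspace, then $B(x)$ is one precisely if $B$ annihilates some
$\sum a_ix_i$ with all $a_i>0$. In that case $\dim B(x)\geq\dim B-j+1$.
\end{enumerate}

\begin{pro}
\label{pro:bound}
A full tight cone $K$ of rank $r\geq2$ satisfies $\dim K\le h_r$. If equality
holds, then no interior point of $K$ is a sum of $r-1$ elements of $C$.
\end{pro}

\begin{proof}
Fix an interior point $p$, and let $B=p^\perp$ and $b=\dim B=\dim K-1$. Every
non-zero $f\in B$ takes both signs on $X$, so $1\le\rho(f)\le r-1$. By (A1),
\[ \mathcal G=\A_1\otimes\cdots\otimes\A_{r-1} \]
is supported at the origin. The lowest degree of its stalk, and hence of
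$H^*_c(B;\mathcal G)$, is $D=m(1+\cdots+(r-1))=h_r-r$.

By (A3) and (A4), $H_c^k(B;\A^{\otimes j})=0$ for $j\geq1$ and $k\le b-j$. Each
$W_i[1]$ begins in degree $-1$. So the terms of $\mathcal G$ with
$J\neq\emptyset$ have $H^k_c=0$ for $k\le b-r+1$. The cohomology of the term
$J=\emptyset$ begins in degree $b-r+1$. It follows that $D\geq b-r+1$, that is,
$\dim K\le h_r$.

Now assume equality. Let $\delta_i\colon\A_i\to W_i[1]\to\F[1]$ be given by
projection onto $u^0$. The same computation shows that
$\delta=\delta_1\otimes\cdots\otimes\delta_{r-1}$ is injective on
$H_c^D(B;\mathcal G)$, so $\delta\neq0$. Choose any points
$x_1,\ldots,x_{r-1}\in X$ and put $U_i=\{f\in B\mid f(x_i)>0\}$. Restriction to
$x_i$ maps the arrow $W_i\to\A$ to the arrow $\F_B\to\F_{B\setminus U_i}$, whose
cone is $\F_{U_i}[1]$. Thus $\delta_i$ factors through $\F_{U_i}[1]$, and $\delta$
factors through $\F_{U_1\cap\cdots\cap U_{r-1}}[r-1]$. Hence some $f$ with
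$f(p)=0$ is positive on all $x_i$, and $p$ is not a non-negative combination of
them.
\end{proof}

Together with Example~\ref{exa:manifold} this proves our first result.

\begin{thm}[Maximal codimension]
\label{thm:bound}
A tight substantial topological embedding $\D P^n\to\mathbb{E}^N$ satisfies
$N\le N_m(n)$. The Veronese embedding attains this bound. \qed
\end{thm}

\begin{rem}
The proof does not use injectivity, so the bound holds for all tight continuous
maps. It also applies to any closed manifold with the same cohomology ring, and
to the Cayley plane with $m=8$. For projective planes the bound goes back to
Kuiper, see \cite{Kui2}.
\end{rem}

Other choices of $B$ and of the factors give statements of Carath\'eodory type.

\begin{lem}
\label{lem:cara}
Let $K$ be a tight cone of rank $r$ and $F\neq0$ a proper face of rank $s$.
\begin{enumerate}
\item[(a)] Every $p\in K$ is a sum of $\rk p$ elements of $C$.
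\item[(b)] If $K$ is full, then every interior point $p$ is, modulo $\lin F$, a
sum of $r-s$ elements of $C$.
\item[(c)] If $s=r$ and $x\in C\setminus F$, then $x+v\in C$ for some non-zero
$v\in\lin F$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma~\ref{lem:topset} we may assume that $p$ is interior. Use the zero
face and $B=p^\perp$. Then $\A_1\otimes\cdots\otimes\A_r=0$, while its term
$J=\emptyset$ has non-zero cohomology. So another term has non-zero cohomology.
By (A3) and (A4), a positive combination of at most $r$ points of $X$ is a
multiple of $p$, necessarily a positive one.

(b) Use the face $F$ and $B=(\lin F+\R p)^\perp$. The product
$\A_s\otimes\cdots\otimes\A_{r-1}$ is non-zero and supported at the origin. Its
term $J=\emptyset$ is zero since $W_s=0$. As before we get
$\sum a_ix_i\in\lambda p+\lin F$, with $a_i>0$ and with between $1$ and $r-s$
points $x_i\in X\setminus F$. If $\lambda\le0$, then
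$\sum a_ix_i-\lambda p\in K\cap\lin F=F$, which would force $x_i\in F$. So
$\lambda>0$.

(c) Use the face $F$ and $B=(\lin F+\R x)^\perp$. Then $\A=0$, so $H_c^*(Y_1)=0$.
The fibres of $Y_1$ equal $B$ over $\Phi=(X\setminus F)\cap(\lin F+\R x)$, and
they are closed half-spaces elsewhere. Hence $H_c^*(\Phi)=0$, and $\Phi$ is not a
single point. It therefore contains a point $\lambda x+v$ with
$0\neq v\in\lin F$, and $\lambda>0$ as in (b).
\end{proof}

\section{The faces of an extremal cone}
\label{sec:faces}

Throughout this section $K$ is extremal of rank $r$. Since $K$ is full, its
points of rank $r$ are exactly its interior points.

\begin{pro}
\label{pro:rank}
The rank of $p\in K$ is the least number of elements of $C$ with sum $p$. In
particular, rank is subadditive. Moreover, one can reach the interior of $K$ by
adding $r-\rk p$ elements of $C$ to $p$.
\end{pro}

\begin{proof}
Let $p\neq0$ lie in the relative interior of a proper face $F$. By
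Lemma~\ref{lem:cara}(b), there is a sum $p'$ of $r-\rk p$ elements of $C$ and a
$v\in\lin F$ with $p'+v$ interior. Since $v\le tp$ for large $t$, the point $p'+p$
is interior. For $p=0$ the last assertion is Lemma~\ref{lem:cara}(a), and for
interior $p$ it is trivial. By Proposition~\ref{pro:bound}, $p$ is not a sum of
fewer than $\rk p$ elements of $C$. Now apply Lemma~\ref{lem:cara}(a).
\end{proof}

\begin{pro}
\label{pro:faces}
Let $F$ be a face of rank $s\geq2$. Then $\dim F=h_s+j$ with $j\geq0$, and
\[ Z_F=\{f\in F^*\mid\rk(F\cap\ker f)=s\} \]
has the compactly supported cohomology of $\R^j$. If $j=0$, then $F$ is extremal.
In general, $F$ is the join of its extremal faces of rank $s$.
\end{pro}

\begin{proof}
Apply the construction of Section~\ref{sec:bound} to the tight cone $F$ and its
zero face. Take either $B=\partial F^*$, or $B=p^\perp$ with $p$ in the relative
interior of $F$. In both cases $B$ is homeomorphic to $\R^{\dim F-1}$, and
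$\rho\geq1$ on $B$. By Proposition~\ref{pro:rank}, any $s-1$ points of $X\cap F$
lie in a proper face of $F$. So for at most $s-1$ points, $B(x)$ is a closed convex
cone which is not a linear subspace. Thus only the term $J=\emptyset$ of
$\A_1\otimes\cdots\otimes\A_{s-1}$ has cohomology, and (A1) gives
\[ H_c^*(Z)\otimes\bigotimes_{i=1}^{s-1}W_s/W_i\ \cong\
H_c^*(B)\otimes\bigotimes_{i=1}^{s-1}W_i[1]. \]
Both products over $i$ have dimension $(s-1)!$. Comparing lowest degrees, we see
that $H^*_c(Z)$ is one-dimensional and lies in degree $j=\dim F-h_s$. For
$B=\partial F^*$ we have $Z=Z_F$, which proves the first assertions.

If $j=0$, then the cone $Z$ is compact, so $Z=\{0\}$ for all these choices of $B$.
This says that $F$ is full. If $j>0$, then $Z_F\neq\{0\}$, so $F$ has a proper face
of rank $s$. Hence every face of rank $s$ contains an extremal one. Suppose that
all those in $F$ lie in $\ker g$, with $0\neq g\in F^*$. Then
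$Z_F+\R_{\geq0}\,g=Z_F$. The non-empty fibres of the projection of $Z_F$ along $g$
are closed half-lines, so $H_c^*(Z_F)=0$, a contradiction.
\end{proof}

\begin{defi}[Flats, lines and hyperplanes]
A \emph{flat} is a face of rank $1$, that is, a non-zero face contained in $C$. A
\emph{line}, a \emph{plane} or a \emph{hyperplane} is an extremal face of rank $2$,
$3$ or $r-1$, respectively.
\end{defi}

A non-zero face is a flat unless it contains a line. Since lines have dimension
$m+2$, every $2$-dimensional face is a flat. From now on we assume $r\geq3$.

\medskip
\noindent
{\bf Schur complements.}
Call $J$ a \emph{Schur face} if, for every $p\in K$, the set
$\{w\in\lin J\mid w\le p\}$ has a greatest element $S_J(p)$. This element lies in
$J$ and in every face containing $p$. Rays are Schur faces. So are direct summands
of Schur faces, and so are intersections of Schur faces, with
$S_{J\cap J'}=S_J\circ S_{J'}$.

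\begin{lem}
\label{lem:schur}
Every hyperplane $H$ is a Schur face, and $p-S_H(p)\in C$ for all $p\in K$.
Moreover, for every face $G$ and every Schur face $J$:
\begin{enumerate}
\item[(S1)] $\rk(G\cap H)\geq\rk G-1$. In particular, lines meet hyperplanes.
\item[(S2)] $\lin J\cap\lin G=\lin{J\cap G}$.
\item[(S3)] If $J$ is a facet of $G$, then $G=J\oplus w$ for a ray $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p$ be interior. By Lemma~\ref{lem:cara}(b), $p=x+v$ with $x\in C$ and
$v\in\lin H$. Suppose that $x+w\in K$ with $w\in\lin H\setminus H$. Choose $h$ in
the relative interior of $H$ such that $w+h$ lies on the relative boundary. Then
$x+w+h$ has rank at most $1+(r-2)$. But any element of $K^*$ vanishing at this
point vanishes on $h$, hence on $\lin H$, hence on $p$. So the point is interior,
a contradiction. This shows that $S_H(p)=v$. For arbitrary $p\in K$, fix an
interior point $p_0$ and take the decreasing limit of $S_H(p+\varepsilon p_0)$ as
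$\varepsilon\to0$.

For (S1), apply the decomposition to a relative interior point of $G$. For (S2),
let $v\in\lin J\cap\lin G$ and choose $p\in G$ with $v\le p$. Then $S_J(p)$ and
$S_J(p)-v$ both lie in $J\cap G$. For (S3), put $w=p-S_J(p)$ with
$p\in G\setminus J$. Every element of $G$ has the form $\lambda w+v$ with
$\lambda\geq0$ and $v\in\lin J$, and $-v\le S_J(\lambda w)=0$.
\end{proof}

\begin{cor}[Exchange]
\label{cor:exchange}
Let $H$ be a hyperplane and $w$ a ray such that $H\oplus w$ is a face. Then
$H=a\oplus q$, where $q$ is a ray and $a\oplus w$ is a hyperplane.
\end{cor}

\begin{proof}
The face $H\oplus w$ is proper for dimension reasons, so it has rank $r-1$. By
Proposition~\ref{pro:faces} it contains a second hyperplane $H'$. Then
$H'=a\oplus w$, where $a=H\cap H'$ is a facet of $H$. Apply (S3).
\end{proof}

\noindent
{\bf Tangential projections.}

\begin{lem}
\label{lem:proj}
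Every maximal flat is disjoint from some hyperplane, and every hyperplane is
disjoint from some maximal flat. If a maximal flat $e$ and a hyperplane $H$ are
disjoint, then $e\vee H=K$, and there is a linear projection
$\pi\colon E\to\lin H$ with $\pi(C)\subset C$ and $K\cap\ker\pi=e$.
\end{lem}

\begin{proof}
\emph{Step 1: If $x\in C$ and $x\vee H=K$, then there is a projection $\pi$ onto
$\lin H$ with $\pi(C)\subset C$ and $\pi(x)=0$.}
Extend $S=S_H$ to the open convex cone $U=\operatorname{int}K+\lin H$ by
$S(p+w)=S(p)+w$. Note that $x\in U$. For $p\in K\cap U$ we have
\begin{equation}
\label{eq:drop}
\rk S(p)\le\rk p-1.
\end{equation}
Indeed, by Proposition~\ref{pro:rank} in $H$, some $h\in H$ of rank at most
$r-1-\rk S(p)$ moves $S(p)$ into the relative interior of $H$. Then $p+h$ is
interior in $K$, so it has rank $r$. In particular, $S=0$ on $C\cap U$.

The map $S$ is homogeneous and superadditive, so $\varphi\circ S$ is concave for
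all $\varphi\in H^*$. Hence $S$ is locally Lipschitz, and it is differentiable on
a dense set invariant under $\lin H$. Applying $p\mapsto p-S(p)$, we find points
of differentiability $y\in C\cap U$ converging to $x$. The derivative $dS_y$ is a
projection onto $\lin H$ which kills $y$. For $p\in C$,
\[ dS_y(p)=\lim_{t\downarrow0}S(y+tp)/t\in C \]
by \eqref{eq:drop}. Let $\pi$ be a limit point of the $dS_y$.

We have $\pi(K)=H$. So $K\cap\ker\pi$ is a face disjoint from $H$, and hence a flat
by (S1). Thus, if $e$ is a maximal flat with $e\vee H=K$, taking $x$ in its
relative interior gives the required projection and shows that $e\cap H=0$. By
Proposition~\ref{pro:rank}, such an $e$ exists for every $H$.

\emph{Step 2: If $e\cap H=0$, then $e\vee H=K$.}
Otherwise $e\vee H$ has rank $r-1$. For $x$ in the relative interior of $e$,
Lemma~\ref{lem:cara}(c), applied in $e\vee H$, gives $x+v\in C$ with
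$0\neq v\in\lin H$. Then $-v\le S_H(x)=0$, so $v\in H$. The flat generated by $x+v$
contains $e$ and $v$, contrary to maximality.

\emph{Step 3: Some hyperplane is disjoint from $e$.}
Choose $f$ negative on $e\setminus0$ with $\rho(f)=1$. Fix an interior point $p_0$
and let $p_1$ minimise $f$ on the compact set $\{p\mid 0\le p\le p_0\}$. Then
$f\le0$ on the face generated by $p_1$, so $\rk p_1\le1$. Likewise $f\geq0$ on the
face generated by $p_0-p_1$. This face is disjoint from $e$ and has rank $r-1$, so
it contains a hyperplane.
\end{proof}

Fix $e$, $H$ and $\pi$ as in Lemma~\ref{lem:proj}. We call a hyperplane
\emph{opposite} if it is disjoint from $e$. For $q\in H$ put
$P(q)=K\cap\pi^{-1}(q)$.

\begin{lem}
\label{lem:fibres}
The projection $\pi$ maps every opposite hyperplane $H'$ isomorphically onto $H$.
If $q_{H'}\in H'$ denotes the point over $q$, then $P(q)$ is the closed convex hull
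of the sets $q_{H'}+e$. Moreover, $P(q+q')=P(q)+P(q')$.
\end{lem}

\begin{proof}
For small $\varepsilon>0$ the set $A=\{x\in X\mid\mathbf1(\pi x)\geq\varepsilon\}$
contains $X\cap H$ and $X\cap H'$. After normalisation, $\pi$ retracts $A$ onto
$X\cap H$. By tightness $H^m(A)$ is spanned by $u$, so the retraction pulls $u$ back
to $u$. Since $u^{r-2}\neq0$ on $X\cap H'$, the image $\pi(H')$ lies in no proper
face of $H$. Thus $\pi$ maps the relative interior of $H'$ into that of $H$. It also
maps relative boundary into relative boundary, because it does not increase rank.
Hence $\pi$ is injective on $\lin{H'}$, and, the dimensions being equal,
$\pi(H')=H$.

Each $P(q)$ is closed and convex with recession cone $e$. Let $\ell\in E^*$ be
positive on $e\setminus0$. Then $\mu(q)=\min_{P(q)}\ell$ is sublinear on $H$. Choose
a linear $\varphi\le\mu$ with equality at a relative interior point $q_0$. The
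functional $g=\ell-\varphi\circ\pi$ lies in $K^*$, is positive on $e\setminus0$, and
vanishes at a point of $P(q_0)$. That point has rank $r-1$, so $\ker g$ contains an
opposite hyperplane $H'$. It follows that
\[ \mu(q)=\ell(q_{H'})=\varphi(q)\qquad\text{for all } q\in H. \]
A closed convex set with recession cone $e$ is determined by the minima of these
functionals $\ell$. Both remaining claims follow.
\end{proof}

For a ray $q$ of $H$ we consider the faces
\[ F_q=K\cap\pi^{-1}(\R_{\geq0}\,q),\qquad
J_q=\bigvee_{H'\text{ opposite}}q_{H'}. \]
By Lemma~\ref{lem:fibres}, $F_q=e+J_q$, and $K$ is the sum of the $F_q$.

\begin{lem}[Splitting]
\label{lem:split}
The face $F_q$ has rank $2$, and every line in $F_q$ contains $J_q$. If $J_q$ lies
in a simplicial Schur face, then $F_q=e\oplus q$. If $F_q=e\oplus q$ for all $q$,
then $K=e\oplus H$.
\end{lem}

\begin{proof}
The rank is at least $2$ by maximality of $e$, and at most $2$ by (S1). A line in
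$F_q$ meets each opposite $H'$, necessarily in $q_{H'}$.

If $J_q$ lies in a simplicial Schur face, then it is itself one, and its rays are
the $q_{H'}$. So $J_q\cap e=0$, and $F_q=e\oplus J_q$ by (S2). The face $e\oplus q$
is larger than $e$. It therefore contains a line, and hence $J_q$. The last claim
holds because $K$ is the sum of the $F_q$.
\end{proof}

\section{The real and complex case: Veronese embeddings and simplices}
\label{sec:rigid}

In this section $m\in\{1,2\}$, accordingly $\D=\R$ or $\C$, and $K$ is extremal of
rank $r\geq3$. We show that $K$ is Hermitian if all its flats are rays, that it is
simplicial otherwise, and that the second case requires $r=3$.

\medskip
\noindent
{\bf Cones whose flats are rays.}

\begin{pro}
\label{pro:herm}
If all flats of $K$ are rays, then $K$ is linearly isomorphic to the Hermitian cone
of $r\times r$ matrices over $\D$, and $C$ corresponds to the matrices of rank at
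most one.
\end{pro}

\begin{proof}
We use induction on $r$. Every ray is a maximal flat. By Lemma~\ref{lem:proj}, the
hyperplanes are maximal proper faces, so they are the only faces of rank $r-1$. By
Proposition~\ref{pro:rank}, every proper face lies in one. Inductively, every face
of rank $2$ is a line. So the join of two distinct rays is a line.

\emph{Step 1: Every line is a cone over an ellipsoid.}
For $r\geq4$ this holds by induction, since lines lie in hyperplanes. For $r=3$, the
rays and lines form a projective plane by (S1). The perspectivity from a ray $x$
between two lines not containing $x$ is induced by the projection $\pi$ for $e=x$.
So it is a linear isomorphism, by Lemma~\ref{lem:fibres}. In any projective plane,
the products of perspectivities act $3$-transitively on a line. Hence the linear
automorphisms of a line $L$ act $3$-transitively on its rays, which make up
$\partial L$.

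A compact cross-section of $L$ has a boundary point with a second order expansion,
by Alexandrov's theorem. It also has a boundary point touching an enclosing sphere.
By transitivity, $\partial L$ has a non-degenerate second order expansion at every
ray. Fix rays $z,z'$, and let $\R^m$ be the intersection of the tangent spaces of
$\partial L$ along them. In suitable coordinates, the rays other than $z$ are
generated by
\[ z'+y+\psi(y)z,\qquad y\in\R^m,\qquad \psi(y)=|y|^2+o(|y|^2). \]
An automorphism fixing $z$ and $z'$ gives a linear map $A$ with
$\psi(Ay)=c\,\psi(y)$, and hence $|Ay|^2=c|y|^2$. These maps are transitive on
$\R^m\setminus0$. So $\psi(y)/|y|^2$ is constant, as required.

\emph{Step 2: A quadratic parametrisation.}
Fix a hyperplane $H$. By induction, or by Step~1 if $r=3$, it is the Hermitian cone
of size $r-1$. Write $H=K\cap\ker g$ with $g\in K^*$. By Lemma~\ref{lem:schur} and
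\eqref{eq:drop}, the set $C\cap\{g=1\}$ projects bijectively onto an open subset of
the affine space $\{g=1\}/\lin H$, which has dimension $d=m(r-1)$. Let $\sigma$ be
the inverse map.

For $y\neq y'$, the line $L=\sigma(y)\vee\sigma(y')$ meets $H$ in a ray $z$, and
$\lin L\cap\lin H=\lin z$ by (S2). By Step~1, $\partial L\cap\{g=1\}$ is a
paraboloid with axis $z$. So $\sigma$ is defined on the whole affine line through
$y$ and $y'$. It is quadratic there, with leading coefficient in $z\setminus0$.
Therefore $\sigma$ is defined everywhere and is a polynomial of degree two. In
suitable coordinates $E=\R\oplus\R^d\oplus\lin H$ we get
\[ \sigma(y)=(1,y,\beta(y)), \]
where $\beta$ is homogeneous quadratic, and $\beta(y)$ is positive semidefinite of
rank one for $y\neq0$. Every ray $z$ of $H$ contains a non-zero value of $\beta$, as
one sees from the line $\sigma(0)\vee z$. So the values of $\beta$ span $\lin H$.

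All $2\times2$ minors of $\beta$ vanish. By unique factorisation,
$\beta_{ij}=a_ib_j$ with homogeneous $a_i,b_j\in\D[y]$. Since the values of $\beta$
span $\lin H$, no two rows and no two columns are constant multiples of each other.
So the $a_i$ and $b_j$ are linear forms. Hermitian symmetry and positivity then give
$b_j=c\,\overline{a_j}$ with a constant $c>0$. After scaling, $\beta=aa^*$, where
$a\colon\R^d\to\D^{r-1}$ is linear and injective, hence bijective. Thus $C$ is the
closure of the cone over $\{(1,a,aa^*)\mid a\in\D^{r-1}\}$. These are the blocks of
the matrices $\binom1a\binom1a^*$.
\end{proof}

\noindent
{\bf Cones with a larger flat.}
The complex planes need one additional lemma.

\begin{lem}
\label{lem:pyramid}
Let $r=3$ and $m=2$. If $I\oplus x$ is a line, where $x$ is a ray, then $I$ is
simplicial.
\end{lem}

\begin{proof}
Call a $3$-dimensional face $J$ \emph{bad} if it is not simplicial and $J\oplus x$ is
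a line for some ray $x$. Let $z(J)$ be the join of all such $x$. A bad face is a flat
and a Schur face.

\emph{Step 1: If $e$ is a maximal flat containing a bad face $J$, then
$e\oplus z(J)$ is a face.}
Every opposite line meets each line $J\oplus x$, necessarily in $x$. So all opposite
lines contain $z(J)$. By Lemma~\ref{lem:fibres}, the face $K\cap\pi^{-1}(z(J))$
equals $e\oplus z(J)$.

\emph{Step 2: A bad face $J$ is not a facet of a flat.}
By (S3), such a flat has the form $J\oplus w$. Let $J\oplus x$ be a line. By Step~1,
$J\oplus w\oplus x$ is a face. Corollary~\ref{cor:exchange} gives
$J\oplus x=a\oplus q$ with $a\oplus w$ a line. As $J$ is not simplicial, $a=J$. So
the flat $J\oplus w$ is a line, which is absurd.

Now suppose that $I$ is bad. Choose a maximal flat $e\supset I$, with $H$ and $\pi$
as in Lemma~\ref{lem:proj}.

\emph{Step 3: $K=e\oplus H$.}
Let $q$ be a ray of $H$. If $F_q$ is a line, then $e=I$ is a facet of it, and
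$F_q=e\oplus q$ by (S3). Otherwise $F_q$ contains several lines. Their intersection
$J$ is a Schur face of dimension at most $3$ containing $J_q$. By
Lemma~\ref{lem:split} it suffices to show that $J$ is simplicial.

If it is not, then $J$ is bad by (S3), and all lines in $F_q$ lie in $J\oplus z(J)$,
which is a face by Step~1. Since $F_q$ is the join of its lines, $F_q=J\oplus z'$
for a face $z'$. We have $I\neq J$ because $q\in J$, so $I\subset z'$. The face
$I\oplus q$ of $F_q$ does not contain $J$. Hence it contains no line and is a flat,
contrary to Step~2.

\emph{Step 4: $e$ is polyhedral.}
We now have $\dim e=5$. For each ray $w$ of $e$, Corollary~\ref{cor:exchange} gives a
decomposition $H=a\oplus q$ with $a\oplus w$ a line. Every line in $F_q=e\oplus q$
meets $a\oplus w$, and therefore contains $w$. The intersection of the lines in $F_q$
has the form $c\oplus q$ with $\dim c\le2$. So each $q$ occurs for at most two rays
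$w$. Since $H$ has at most four rays as direct summands, $e$ has finitely many rays.

It follows that $I$ is a facet of some face of $e$, contrary to Step~2.
\end{proof}

\begin{lem}
\label{lem:lines}
If $r=3$ and $K$ has a flat of dimension at least $2$, then all lines are simplicial.
\end{lem}

\begin{proof}
A line with a ray as a direct summand is simplicial. This is clear for $m=1$, and it
is Lemma~\ref{lem:pyramid} for $m=2$. The intersection of two distinct lines has
dimension at most $2$ or is a facet of both, so by (S3) it is simplicial as well.

Let $e$ be a flat of largest dimension, with $H$ and $\pi$ as before. By
Lemma~\ref{lem:split}, each $F_q$ is a line or equals $e\oplus q$.

Suppose first that $m=2$ and $\dim e=2$. Then the $4$-dimensional cone $H$ has no
facets, so it has at least five rays. A linear relation among five rays has one side
with at most two terms, and the face generated by that side contains a further ray.
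Since proper faces of $H$ have dimension at most $2$, we obtain rays $q,q'$ with
$q+q'$ in the relative interior of $H$. The fibre $P(q+q')$ has dimension
$h_3-h_2=5$. But $P(q)$ and $P(q')$ have dimension at most $3$, and both contain a
translate of $e$. So their sum has dimension at most $4$, contrary to
Lemma~\ref{lem:fibres}.

Hence $\dim e\geq m+1$, and $F_q\subset\lin e+\R q$ for all $q$. It follows that
$E=\lin e\oplus\lin H$, so $\dim e=2m+1$. Then no $F_q$ is a line, and $K=e\oplus H$.
By Corollary~\ref{cor:exchange}, $H$ has a ray as a direct summand, so $H$ is
simplicial. Every line $L=(L\cap e)\oplus(L\cap H)$ meets $H$, and so it too has a
ray as a direct summand.
\end{proof}

\begin{pro}
\label{pro:simplex}
If $K$ has a flat of dimension at least $2$, then $K$ is simplicial. Moreover, every
ray lies in a hyperplane, and the maximal flats are precisely the faces complementary
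to the hyperplanes.
\end{pro}

\begin{proof}
We use induction on $r$. Let $e$, $H$ and $\pi$ be as in Lemma~\ref{lem:proj}. We
claim that
\begin{equation}
\label{eq:split}
K=e\oplus H\quad\text{if $\dim e\geq2$ or if all hyperplanes are simplicial.}
\end{equation}
For $r=3$ this follows from Lemmas~\ref{lem:lines} and~\ref{lem:split}. Let $r\geq4$.
By induction and Proposition~\ref{pro:herm}, every hyperplane is simplicial or
Hermitian, and every ray $q$ of $H$ lies in a hyperplane $a$ of $H$. Consider the
proper face $G=K\cap\pi^{-1}(a)$. For some $x\in C$ we have $a\vee x=H$, and so
$G\vee x\supset e\vee H=K$. Therefore $G$ has rank $r-1$ and contains a hyperplane
$H''$.

For opposite $H'$, the face $H'\cap G\cong a$ has dimension $h_{r-2}$. It contains
$H'\cap H''$, which has rank at least $r-2$ by (S1). By Proposition~\ref{pro:faces}
the two are equal. Thus $J_q\subset H''$. If $H''$ is simplicial, then
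Lemma~\ref{lem:split} applies. If $H''$ is Hermitian, then $\dim e\geq2$, and $J_q$ is
a ray or a line. If it were a line, it would be the only line in $F_q$. This would give
$e\subset F_q=J_q\subset H''$, which is impossible. So $J_q$ is a ray, and again
Lemma~\ref{lem:split} applies. This proves \eqref{eq:split}.

Now choose $e$ with $\dim e\geq2$. By \eqref{eq:split} and
Corollary~\ref{cor:exchange}, every ray of $K$ lies in a hyperplane, and $H$ has a ray
as a direct summand. So $H$ has a $2$-dimensional face. For $r\geq4$, $H$ is thus
simplicial by induction. Every hyperplane meets $H$ in rank at least $2$, so it also
has a $2$-dimensional face and is simplicial. For $r=3$ all hyperplanes are simplicial
by Lemma~\ref{lem:lines}. Hence \eqref{eq:split} holds for all disjoint pairs $e,H$.
By Lemma~\ref{lem:proj}, every hyperplane is a direct summand of $K$. Therefore so is
every ray, and all assertions follow.
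\end{proof}

\noindent
{\bf Simplicial cones of higher rank.}
Arnoux and Marin \cite{AM} proved that triangulations of $\R P^n$ and $\C P^n$,
$n\geq3$, need more than $h_{n+1}$ vertices. We give a direct proof of the version
needed here.

\begin{pro}
\label{pro:nosimplex}
If $r\geq4$, then $K$ is not simplicial.
\end{pro}

\begin{proof}
Suppose that it is. Passing to hyperplanes, we may assume $r=4$. We regard faces as
sets of vertices, of which there are $6m+4$. By Proposition~\ref{pro:simplex}, maximal
flats have $3m+1$ vertices. Inside a plane they have $2m+1$ vertices and are the
complements of the lines.

Let $G$ have rank $s\geq2$ and $h_s+j$ vertices. The complements in $G$ of its extremal
faces of rank $s$ are the maximal simplices of a complex $\Sigma_G$, and $Z_G$ is the
cone over $\Sigma_G$. By Proposition~\ref{pro:faces}, $\Sigma_G$ has the homology of
$S^{j-1}$. Its links are complexes of the same kind. So $\Sigma_G$ consists of two
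points if $j=1$, and it is a polygon if $j=2$. By induction on $j$, any two extremal
faces of rank $s$ in $G$ are connected by exchanges of single vertices. In particular:
\begin{equation}
\label{eq:two}
\text{a set of $m+3$ vertices contains either no line or exactly two.}
\end{equation}

\emph{The case $m=1$.} Apply \eqref{eq:two} to a fixed line together with each of the
seven other vertices. We find a pair $a,b$ lying in four lines $\{a,b,x_i\}$. By
\eqref{eq:two}, no $\{a,x_i,x_j\}$ is a line, and then no $\{x_i,x_j,x_k\}$ is one. So
$\{a,x_1,\ldots,x_4\}$ is a flat with five vertices, a contradiction.

\emph{The case $m=2$.} Let $\tau$ be a flat with five vertices and $G$ its complement.
The link of $\tau$ in $X$ is the polygon $\Sigma_G$. We claim that it has at most four
vertices. Otherwise it has consecutive vertices $v,w,v'$ and an edge disjoint from them.
The complement of this edge in $G$ is a plane $H$ containing $v,w,v'$. Put
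$D=G\setminus\{v,w,v'\}$. Both $D\cup v$ and $D\cup v'$ are planes. So for a triple
$t\subset D$,
\begin{equation}
\label{eq:twin}
t\cup v\text{ is a line}\iff D\setminus t\text{ is a flat}\iff t\cup v'\text{ is a line}.
\end{equation}
The link of $\{v,v'\}$ in $X\cap H$ is $\Sigma_{H\setminus\{v,v'\}}$. It has Euler
characteristic $2$, and each of its edges lies in two triangles. With $f_0\le7$ vertices
it has $3f_0-6$ edges, so it contains no complete graph on six vertices. Hence some
$\{v,v',x,y\}\subset H\setminus w$ is a line. By \eqref{eq:two} and \eqref{eq:twin}, an
exchange inside $H\setminus w$ can remove neither $v$ nor $v'$ from such a line. So all
lines in $H\setminus w$ contain $v$. Then $H\setminus\{v,w\}$ is a flat with seven
vertices inside a plane, which is impossible. This proves the claim.

For a maximal flat $\sigma$, let $\sigma^+$ be the union of $\sigma$ and its seven
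neighbours under exchange. It has at most $14$ vertices. Since all the polygons above are
triangles or quadrilaterals, neighbouring maximal flats have the same $\sigma^+$. Two
maximal flats with a common vertex are connected by exchanges, and $X$ is connected. So
$\sigma^+$ contains all $16$ vertices, a contradiction.
\end{proof}

\begin{thm}[Main theorem on tight embeddings in maximal codimension]
\label{thm:main}
Let $X$ be the image of a tight substantial topological embedding of $\R P^n$ into
$\mathbb{E}^{n(n+3)/2}$, or of $\C P^n$ into $\mathbb{E}^{n(n+2)}$. If $n\geq3$, then $X$
is projectively equivalent to the image of the Veronese embedding. If $n=2$, the only
other possibility is that $X$ is a subcomplex of a simplex with $6$ or $9$ vertices,
respectively.
\end{thm}

\begin{proof}
By Example~\ref{exa:manifold}, the cone over $X$ is extremal of rank $n+1$. If all its
flats are rays, apply Proposition~\ref{pro:herm}; a linear isomorphism of cones induces a
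projective transformation of their cross-sections. Otherwise $K$ is simplicial by
Proposition~\ref{pro:simplex}, and $C$ is a union of faces by Proposition~\ref{pro:rank}.
By Proposition~\ref{pro:nosimplex}, this requires $n=2$.
\end{proof}

The Veronese embedding contains no straight segment. So we obtain:

\begin{cor}
\label{cor:poly}
For $n\geq3$, a tight polyhedral $\R P^n$ spans fewer than $n(n+3)/2$ dimensions, and a
tight polyhedral $\C P^n$ spans fewer than $n(n+2)$ dimensions. \qed
\end{cor}

\section{Open problems}
\label{sec:problems}

\begin{enumerate}
\item What is the maximal codimension of a tight polyhedral $\R P^3$?

\smallskip\noindent
The example in \cite{KS} spans $6$ dimensions, and Corollary~\ref{cor:poly} allows at
most $8$.

\item Do $\R P^4$ and $\C P^3$ have tight polyhedral embeddings \cite{KS}?

\smallskip\noindent
By Corollary~\ref{cor:poly}, they would span at most $13$ and $14$ dimensions,
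respectively.

\item Does Theorem~\ref{thm:main} extend to $\mathbb{H}P^n$?

\smallskip\noindent
Sections~\ref{sec:bound} and~\ref{sec:faces} apply for all $m$, but the classification of
extremal cones fails for $m=4$ and $\F=\mathbb{Q}$. The map
$z\mapsto\operatorname{Re}(zz^*)$ embeds the quotient of $\C P^{2n}$ by complex conjugation
into the real symmetric matrices of size $2n+1$. Its non-empty half-space sections retract
onto quotients of projective subspaces. So it defines a full tight cone of rank $n+1$ and
dimension $(n+1)(2n+1)=h_{n+1}$. For $n\geq2$ this cone has $3$-dimensional flats without
being simplicial. A proof for $\mathbb{H}P^n$ must therefore use more than these rational
properties.
\end{enumerate}

\end{document}
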